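\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gr}{\mathrm{gr}}
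\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\ta}{{\tilde\alpha}}
\newcommand{\tb}{{\tilde\beta}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title[Linear Moufang sets]{Linear Moufang sets -- a classification via inversions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Jordan geometry in which any two distinct points are transversal is a {\em Moufang set}, that is, the geometry of a split $BN$-pair of rank one. We classify, in every characteristic, the infinite proper Moufang sets with nilpotent root groups whose little projective group is linear. They come from simple algebraic groups of relative rank one or, in characteristic $2$ and $3$, from their classical, mixed and twisted relatives. This extends the theorem of Hering, Kantor, Seitz and Shult from finite groups to all linear groups. No topology or field of definition is assumed: the field is constructed from the inversions. It follows that a proper infinite linear Moufang set, with arbitrary root groups, is special if and only if its root groups are abelian, if and only if it is the projective line of a {\em quadratic Jordan division algebra}.
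\end{abstract}

\maketitle

\section*{Introduction}

By Hua's identity, addition and inversion determine the product $xyx$ of a skew field. Bertram's {\em Jordan geometries} \cite{Be13} develop this into a system of axioms on inversions $J^{xz}_a$ of a set $\cX$. To recover a Jordan structure from them, he adds a regularity hypothesis: the geometry must extend functorially to Weil algebras. He asks for a method that needs no differential calculus. Already in rank one, the question of how much algebra is forced by the inversions alone leads to the classification problem for Moufang sets. In this work we solve that problem for linear groups, allowing the translation groups to be nilpotent.

\subsection{Jordan geometries and Moufang sets}
A {\em Moufang set} is a set $\cX$ with at least three elements and a family of permutation groups $U_x$, $x\in\cX$, called {\em root groups}. Each $U_x$ fixes $x$, is simply transitive on $\cX\setminus\{x\}$, and permutes the root groups by conjugation. The root groups generate the {\em little projective group} $G$, which is $2$-transitive. We call $\cX$ {\em proper} if $G$ is not sharply $2$-transitive, and {\em linear} if $G$ is isomorphic, as an abstract group, to a subgroup of $\GL_n(\Omega)$ for some field $\Omega$. We always take $\Omega$ algebraically closed, of characteristic $p\geq 0$.

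Moufang sets with nilpotent root groups are essentially the same as split $BN$-pairs of rank one, and as Timmesfeld's abstract rank one groups (see \cite{DS09}). If any two distinct points of a Jordan geometry are transversal, then its translation groups make it a Moufang set with abelian root groups.

After choosing points $0,\infty$, we may identify $\cX\setminus\{\infty\}$ with $U=U_\infty$. The Moufang set is then determined by $U$ and by the permutation $\tau$ of $U^\#=U\setminus\{1\}$ induced by an element of $G$ that exchanges $0$ and $\infty$. It is called {\em special} if $\tau$ commutes with the inverse of the group $U$.

\subsection{A first example: subsets of the projective line}
Let $U$ be an additive subgroup of $\Omega$ that contains $1$ and the inverses of its non-zero elements. Then $U\cup\{\infty\}$ is a Moufang set, and Hua's identity shows that $U$ is stable under $(x,y)\mapsto x^2y$. If $p\neq2$, polarization shows that $U$ is a field. If $p=2$, it may be any $k^2$-subspace of a field $k$ containing $1$. Both features persist in general: inversions produce a field, and small characteristic produces further families.

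\subsection{The main examples}\label{ssec:list}
Below, $k$ is a subfield of $\Omega$. A {\em Tits endomorphism} $\theta$ of $k$ is one whose square is $r\mapsto r^p$. A {\em very special isogeny} is one that raises the short root coordinates to the $p$-th power and exchanges the two root lengths (see \cite{St67}).

\begin{enumerate}
\item[(A)] {\em Algebraic type.} $\cX$ is the set of proper parabolic $k$-subgroups of an absolutely simple $k$-group of $k$-rank one. The root groups are the groups of $k$-points of their unipotent radicals.

\item[(J)] {\em Jordan type, $p=2$.} $U$ is a Jordan division subring of the Jordan algebra of an $\Omega$-linear involution of $M_d(\Omega)$, or of the Jordan algebra of a finite-dimensional quadratic form over $\Omega$. Here $\tau(x)=x\inv$.

\item[(Q)] {\em Pseudo-quadratic type, $p=2$} (cf.\ \cite[Ch.~11]{TW02}). Let $D$ be a finite-dimensional central division $k$-algebra with a $k$-linear involution $\sigma$. Let $D_0$ be an additive group of symmetric elements, containing $1$ and all $a+a^\sigma$, with $a^\sigma D_0a\subset D_0$ for $a\in D$. Let $\Lambda$ be a finite-dimensional right $D$-space with a non-degenerate hermitian form $f$, and let $q:\Lambda\to D/D_0$ vanish only at $0$ and satisfy
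\[
q(v+w)=q(v)+q(w)+f(v,w),\qquad q(va)=a^\sigma q(v)a .
\]
Then $U=\{(v,t)\mid t\in q(v)\}$, with
\[
(v,t)(w,s)=(v+w,t+s+f(v,w)),\qquad \tau(v,t)=(vt\inv,t\inv).
\]

\item[(S)] {\em Suzuki type, $p=2$} (\cite{Ti62,VM07}). Let $\theta$ be a Tits endomorphism of $k$, and $\Lambda$ a $k^\theta$-subspace of $k$ containing $1$. Then $\cX=(\Lambda\times\Lambda)\cup\{\infty\}$. The element $(a,b)$ of $U$ acts by $(x,y)\mapsto(x+a,y+b+a^\theta x)$, and
\[
\tau(a,b)=(b/N,a/N),\qquad N=N(a,b):=a^{2+\theta}+ab+b^\theta .
\]
\end{enumerate}

\noindent
The last two families are given by a $k$-group $\bG$, a parabolic $k$-subgroup $\bP$ and a subgroup $\Gamma\subset\bG(k)$, subject to the anisotropy condition that {\em distinct $\Gamma$-conjugates of $\bP$ are opposite}. Then $\cX$ is the set of these conjugates, and the root groups are the intersections of $\Gamma$ with their unipotent radicals.

\begin{enumerate}
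\item[(M)] {\em Mixed type $F_4$, $p=2$} (cf.\ \cite{CD13}). Here $k^2\subset\ell\subset k$ are fields, $\bG$ has type $F_4$, and $\pi:\bG\to\bar\bG$ is a very special $k$-isogeny onto an $\ell$-group. The Levi factor of $\bP$ has type $B_3$, $\pi(\bP)$ is defined over $\ell$, and
\[
\Gamma=\{g\in\bG(k)\mid\pi(g)\in\bar\bG(\ell)\}.
\]

\item[(R)] {\em Ree type $G_2$, $p=3$, and outer type $F_4$, $p=2$} (cf.\ \cite{MV06,DSW17}). Here $\theta$ is a Tits endomorphism, $\bG^\theta$ is obtained by applying $\theta$ to the equations of $\bG$, and $\varphi:\bG\to\bG^\theta$ is a very special $k$-isogeny such that $\varphi^\theta\circ\varphi$ is the Frobenius morphism. The group $\bP$ is a Borel subgroup, resp.\ has Levi factor of type $B_2$, $\varphi(\bP)=\bP^\theta$, and
\[
\Gamma=\{g\in\bG(k)\mid\varphi(g)=\theta(g)\}.
\]
\end{enumerate}

\noindent
All these Moufang sets have nilpotent root groups. They are linear, since in each case $G$ is the quotient of a matrix group by its center.

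\subsection{Results}
Our main result says that the list is complete.

\begin{theorem}[Classification]\label{th:main}
Let $\cX$ be an infinite Moufang set with nilpotent root groups whose little projective group $G$ embeds into $\GL_n(\Omega)$. Then either $G$ is sharply $2$-transitive and has a regular abelian normal subgroup, or $\cX$ is of type {\rm(A), (J), (Q), (S), (M)} or {\rm(R)}.

In particular, if $\cX$ is proper and $p\neq2,3$, then $\cX$ is the Moufang set of an absolutely simple algebraic group of relative rank one over a subfield of $\Omega$.
\end{theorem}

\noindent
Some hypothesis on the root groups is needed here, since there are linear sharply $2$-transitive groups without a regular abelian normal subgroup (see \cite{AA26}). No such hypothesis is needed in the next statement. It proves, for linear groups, both standard conjectures on special Moufang sets (see \cite{DS09}).

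\begin{theorem}[Jordan structure without regularity]\label{th:jordan}
For an infinite proper linear Moufang set $\cX$, the following are equivalent:
\begin{enumerate}
\item $\cX$ is special,
\item the root groups are abelian,
\item $\cX$ is the Moufang set of a quadratic Jordan division algebra.
\end{enumerate}
Consequently, an infinite Jordan geometry in which distinct points are transversal, and whose translations generate a linear group, is the projective line of a quadratic Jordan division algebra.
\end{theorem}

\noindent
We do not settle these two conjectures for non-linear groups.

\subsection{Related work}
Finite Moufang sets were classified by Hering, Kantor and Seitz \cite{HKS72} and by Shult \cite{Sh72}. Caprace and Marquis \cite{CM09} and Prasad \cite{Pr11} study split Tits systems in a group that is known beforehand to be the group of $k$-points of an algebraic group. For us, the existence of $k$, and the fact that the root groups contain all rational points, are what has to be proved. Caprace and De Medts \cite{CaD13} classify Moufang sets with torsion-free root groups at infinity of locally finite trees. The link with Jordan algebras is due to De Medts and Weiss \cite{DW06}, and it was extended to structurable algebras in \cite{BDS19}. Gr\"uninger \cite{Gr24} proves the implication (2)$\Rightarrow$(3) under a finite-dimensionality hypothesis on the root groups and conditions on the centroid. His result overlaps with that implication of Theorem \ref{th:jordan}, notably in characteristic $0$.

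Defining a dense subgroup over a field of traces goes back to Vinberg \cite{Vi71} and Pink \cite{Pi98}. Looking for the field in the center of a unipotent group is an idea used by Larsen and Pink \cite{LP11} for finite groups, where counting is available. The description of Suzuki and Ree groups by comparing two representations appears in \cite{Sm18}.

\subsection{Method}
The first part realizes $\cX$ as a dense set of pairwise opposite parabolic subgroups and establishes two principles. The {\em inversion principle} (Lemma \ref{la:inv}) shows that certain rings generated by the stabilizer of two points are fields. The {\em descent principle} (Lemma \ref{la:descent}) shows that all of $G$ is defined over such a field. Together they give type (A), unless $p$ is special for the root system. The second part treats the remaining cases.

\begin{notation}
Boldface letters denote algebraic groups over $\Omega$, identified with their groups of $\Omega$-points, and topological terms refer to the Zariski topology. We write $\g$ for the Lie algebra of $\bG$, $\bU_\alpha=\{x_\alpha(r)\mid r\in\Omega\}$ for its root groups, $\ta$ for the highest root and $\tb$ for the highest short root. Roots are numbered as in Bourbaki's tables. A {\em $k$-form} of an $\Omega$-vector space is the $k$-span of a basis. For rationality questions we follow \cite{Bo91}. In particular, the closure of a set of $k$-points is defined over $k$, and so is a morphism sending a dense set of $k$-points to $k$-points.
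\end{notation}

\section*{FIRST PART: FROM INVERSIONS TO FIELDS}

\section{The Zariski closure}

Until the end of Section \ref{sec:twisted}, $\cX$ satisfies the hypotheses of Theorem \ref{th:main}. Let $U=U_\infty$, $U^-=U_0$, $B=G_\infty$ and $H=G_{0,\infty}$, and let $\mu\in G$ exchange $0$ and $\infty$. Then
\begin{equation}\label{eq:bruhat}
B=UH,\qquad G=B\cup U\mu B=U^-HU\cup\mu B .
\end{equation}

\begin{lemma}\label{la:quot}
Every proper quotient of $G$ is nilpotent. If $G$ is virtually solvable, then it is sharply $2$-transitive and has a regular abelian normal subgroup.
\end{lemma}

\begin{proof}
A normal subgroup $A\neq1$ is transitive. Hence $AU$ contains all root groups, and $G=AU$. An infinite virtually solvable group has an abelian normal subgroup $A\neq1$. Such an $A$ is regular, so $B=(A\cap B)U=U$.
\end{proof}

\noindent
From now on we assume that $G$ is not virtually solvable.

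\begin{theorem}[Realization in a flag variety]\label{th:closure}
The group $G$ embeds as a dense subgroup into a simple adjoint group $\bG$ in such a way that
\begin{enumerate}
\item the closures $\bP$, $\bP^-$ of $G_\infty$, $G_0$ are opposite proper parabolic subgroups,
\item the closures $\bU$, $\bU^-$ of $U$, $U^-$ are their unipotent radicals,
\item $H$ is dense in $\bL=\bP\cap\bP^-$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the identity component of the closure of $G$ in $\GL_n(\Omega)$, and let $\bG_0\neq1$ be the adjoint group of its quotient by the radical. Conjugation maps $G$ to the algebraic group $\mathrm{Aut}(\bG_0)$, and the closure $\bG$ of the image has identity component $\bG_0$. This map is injective by Lemma \ref{la:quot}.

Let $\bB$, $\bU$ be the closures of $B$, $U$ in $\bG$. The group $\bU$ is infinite, nilpotent and normal in $\bB$, so $\bB^\circ\neq\bG_0$. By (\ref{eq:bruhat}), $\bU\mu\bB$ is therefore dense in $\bG$. Hence some double coset $\bU^\circ g\bB^\circ$ is dense in $\bG_0$.

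We show that $\bU^\circ$ is unipotent. Its unique maximal torus $\bT_1$ is normal in $\bB^\circ$, hence central. For $t\in\bT_1$, the commutators $txt\inv x\inv$ with $x\in\bB^\circ g\bB^\circ$ are thus all conjugate. So the characteristic polynomial of $\mathrm{Ad}(txt\inv x\inv)$ is independent of $x\in\bG_0$, and all these commutators are unipotent. If $\bT_1\neq1$, choose a maximal torus containing it and a root $\alpha$ that is non-trivial on $\bT_1$. For $x$ representing the reflection $s_\alpha$, the commutator is $\alpha^\vee(\alpha(t))$. This is semisimple, and non-trivial for general $t$. Hence $\bT_1=1$.

By the Borel--Tits theorem \cite{BT71}, there is a parabolic subgroup $\bP$ of $\bG_0$ that contains the normalizer of $\bU^\circ$ and satisfies $\bU^\circ\subset R_u(\bP)$. Now
\[
\dim\bG_0\leq\dim\bU^\circ+\dim\bB^\circ\leq\dim R_u(\bP)+\dim\bP=\dim\bG_0 ,
\]
so $\bU^\circ=R_u(\bP)$ and $\bB^\circ=\bP$.

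Next, $\bU$ is connected. Indeed, let $u\in\bU$. It normalizes $\bP$, and $[u,\bP]\subset\bU^\circ$. After multiplication by an element of $\bU^\circ$, it normalizes a Levi subgroup of $\bP$, and then it centralizes that subgroup. An automorphism of $\bG_0$ that fixes a maximal torus pointwise belongs to this torus. The roots of the Levi subgroup take the value $1$ at $u$, and so do the roots of $\bU^\circ$, because $\bU$ is nilpotent. Thus $u=1$.

It follows that $G\subset\bG_0$. By Lemma \ref{la:quot}, the projection onto a simple factor is injective on $G$, so we may assume that $\bG=\bG_0$ is simple. Put $\bP^-=\mu\bP\mu\inv$. As $\bU\mu\bP$ is dense, $\bU\cap\bP^-$ is finite. With respect to a maximal torus in $\bP\cap\bP^-$, no root of $\bU$ is therefore a root of $\bP^-$. Since $\dim\bP^-=\dim\bP$, the two groups are opposite. Finally, $H$ is dense in $\bL$ because $UH$ is dense in $\bP$.
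\end{proof}

Since $B$ is a maximal subgroup, we have $G\cap\bP=B$ and $G\cap\bU=U$. We regard $\cX$ as a dense subset of $\bG/\bP$; its points are pairwise opposite. Properties (1) -- (3) are preserved by bijective isogenies. The center of $U$ is non-trivial, and by density it lies in the center $\bZ$ of $\bU$:
\begin{equation}
Z:=U\cap\bZ\neq1 .
\end{equation}

\section{Inversions and fields of definition}

\subsection{Invertible elements}
Let $\bS$ be the connected center of $\bL$. For $t\in\bS$ put $t^\natural=t\,\mu t\inv\mu\inv$. This depends only on the coset $\mu\bL$. If the Weyl group contains $-1$, then $t^\natural=t^2$.

\begin{definition}
An element $u\in\bU$ is {\em invertible} if $u\bP^-u\inv$ is opposite to $\bP^-$, that is, if $u$ lies in the open cell $\bU^-\mu\bL\bU^-$. Its component in $\mu\bL$ is called the {\em inversion} $\mu(u)$.
\end{definition}

\noindent
The map $u\mapsto\mu(u)$ is a morphism, and it commutes with conjugation by $\bL$. Every $u\in U^\#$ lies in $U^-\mu HU^-$. So it is invertible, and $\mu(u)\in G$.

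\begin{lemma}[Inversion principle]\label{la:inv}
Let $u\in U^\#$ and $t\in\bS$. Then
\[
t^\natural=\mu(tut\inv)\,\mu(u)\inv .
\]
In particular, $t^\natural\in H$ if $tut\inv\in U$, and $t^\natural=1$ if $t$ centralizes $u$.
\end{lemma}

\begin{proof}
The right hand side equals $t\mu(u)t\inv\mu(u)\inv$.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{la:posner}
Let $V$ be a finite-dimensional $\Omega$-space, and $E$ a unital subring of $\End(V)$ that spans $\End(V)$ over $\Omega$. Then the center of $E$ consists of scalars. If $k$ is its field of fractions, then $kE$ is a $k$-form of $\End(V)$, and $\tr(E)\subset k$.
\end{lemma}

\begin{proof}
The ring $E$ is prime and satisfies a polynomial identity. By Posner's theorem (\cite[\S1.7]{Ro80}), $kE$ is a finite-dimensional central simple $k$-algebra. The surjection $kE\otimes_k\Omega\to\End(V)$ is thus bijective, and the trace restricts to the reduced trace.
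\end{proof}

\noindent
By density and Burnside's theorem, this applies to the ring generated by $H$ on any irreducible rational $\bL$-module.

Let $(\rho,W)$ be a non-trivial irreducible rational representation of $\bG$. The fixed space $W^\bU$ is the highest weight space of $\bS$, and it is the irreducible $\bL$-module with the same highest weight as $W$ (\cite[II.2.11]{Ja03}). Let $e$ be the $\bS$-equivariant projection onto $W^\bU$. Since $\mu W^\bU$ is the lowest weight space, we have
\begin{equation}\label{eq:corner}
e\rho(g)e=\begin{cases}\rho(h)e&\text{if } g\in U^-hU,\ h\in H,\\ 0&\text{if } g\in\mu B.\end{cases}
\end{equation}
By (\ref{eq:bruhat}), these two cases cover all of $G$.

\begin{lemma}[Descent principle]\label{la:descent}
Let $k\subset\Omega$ be a field containing the traces of $H$ on $W^\bU$.
\begin{enumerate}
\item The algebra $k\rho(G)$ is a $k$-form of $\End(W)$.
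\item Suppose that $\bG$ is adjoint, and that for each root $\alpha$ some weight $\nu$ of $W$ satisfies $\langle\nu,\alpha^\vee\rangle\neq0$ in $\Omega$. Then $\rho$ is a closed immersion, and $\bG$ has a $k$-structure such that $G\subset\bG(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\rho(G)$ spans $\End(W)$, hence so do the elements $\rho(a)e\rho(b)$ with $a,b\in G$. Choose a basis among the latter. For $g\in G$,
\[
\tr\bigl(\rho(g)\,\rho(a)e\rho(b)\bigr)=\tr\bigl(e\rho(bga)e\bigr)\in k
\]
by (\ref{eq:corner}). So $k\rho(G)$ lies in the $k$-span of the dual basis. Since it spans $\End(W)$, it equals this $k$-span.

(2) The map $\rho$ is injective on points. The ideal $\ker d\rho$ contains no root space $\g_\alpha$, since by hypothesis $[\g_\alpha,\g_{-\alpha}]$ acts non-trivially. It therefore lies in the Lie algebra of the maximal torus and is killed by all $d\alpha$. As $\bG$ is adjoint, it is zero. Finally, $\rho(\bG)$ is the closure of a set of $k$-points for the $k$-structure given by (1).
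\end{proof}

\noindent
In the situation of (2), $k$ is infinite. The groups $\bP,\bP^-,\bU,\bU^-,\bL$ are defined over $k$, being closures of subgroups of $G$.

\subsection{Leading terms}\label{ssec:lead}
Let $\bS_1\subset\bS$ be a torus, and $\hgt$ an injective homomorphism from its character group to $\mathbb R$ that is positive on the weights of $\bU$. For such a weight $\gamma$, let $\bU_{\geq\gamma}$ be generated by the root groups of height at least $\hgt(\gamma)$. Taking the root coordinates of weight $\gamma$ defines a homomorphism $\bU_{\geq\gamma}\to\g_\gamma$, the {\em leading term}. In a faithful representation it is the component of weight $\gamma$ of the matrix of $u$. Hence it is $\bL$-equivariant, and it is defined over $k$ if $\bG$ is and $\bS_1$ is $k$-split.

For a subgroup $A\subset\bU$, let $\gr_\gamma A$ be the image of $A\cap\bU_{\geq\gamma}$ in $\g_\gamma$. We use two evident facts. First, subgroups $A\subset A'$ with $\gr_\gamma A=\gr_\gamma A'$ for all $\gamma$ are equal. Second, a $k$-subspace of $\g_\gamma(k)$ contains all $k$-points of its $\Omega$-span.

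\subsection{From root groups to points}\label{ssec:points}
Suppose that $G\subset\Gamma$, where $\Gamma$ is $\bG(k)$ or is as in (M) or (R), and that $U=\Gamma\cap\bU$. Then {\em $\cX$ is the $\Gamma$-orbit of $\bP$.} Indeed, a point $y$ of this orbit is opposite to some point of the dense set $\cX$. Applying $G$, we may take that point to be $\infty$. Then $y=u\cdot0$ for a unique $u\in\bU$, and $u\in\bU(k)$ because $y$ is $k$-rational. In case (M), $\pi(u)$ is $\ell$-rational because $\pi(y)$ is. In case (R), $\varphi(y)=\theta(y)$ and uniqueness give $\varphi(u)=\theta(u)$. So $u\in\Gamma\cap\bU=U$, and $y\in\cX$.

\section{The ordinary case}

\begin{definition}
We call $\bG$ {\em singular} if $p=2$ and its type is $A_1$, $B_n$, $C_n$ or $F_4$, or if $p=3$ and its type is $G_2$. Otherwise we call it {\em ordinary}.
\end{definition}

\begin{theorem}\label{th:ordinary}
If $\bG$ is ordinary, then $\cX$ is of type {\rm(A)}.
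\end{theorem}

\begin{proof}
{\em Step 1: the center.} By Chevalley's commutator formulae, the groups of two non-opposite roots commute if and only if the sum of the roots is not a root. (For $G_2$ and $p=2$, a commutator with a coefficient $\pm2$ has further terms with coefficient $\pm3$.) The group $\bZ$ is generated by the root groups it contains (\cite[14.4]{Bo91}), so its set of roots is the same as in characteristic $0$. These are the roots that agree with $\ta$ on $\bS$. Thus $\bZ$ is a vector group on which $\bS$ acts through $\ta$. It is an irreducible $\bL$-module by \cite[Th.~2]{ABS90}; for $G_2$ this is clear, since $\bZ$ is a line or the natural module of $\SL_2$. Hence $\bZ\cong W^\bU$, where $W$ is the irreducible $\bG$-module of highest weight $\ta$.

\smallskip
{\em Step 2: the grading.} Fix $z\in Z^\#$ and put $\lambda(r)=\mu(rz)\mu(z)\inv$ for $r\in\Omega^\times$. By Lemma \ref{la:inv}, $\lambda(\ta(t))=t^\natural$ for $t\in\bS$. So the morphism $\lambda$ is a cocharacter of $\bS$.

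For a weight $\beta$ of $\bS$ on $\bU$, let $\beta'(t)=\beta(\mu t\inv\mu\inv)$. Since $\mu$ exchanges $\bU$ and $\bU^-$, as well as their centers, $\beta'$ is again a weight of $\bU$, and $\ta'=\ta$. On $\bS$ we have
\[
\langle\beta,\lambda\rangle\,\ta=\beta+\beta' .
\]
Evaluate this on a cocharacter of $\bS$ that is positive on the roots of $\bU$. We get $0<\langle\beta,\lambda\rangle\leq2$, with equality exactly for $\beta=\ta$. Thus $\lambda$ has weight $2$ on $\bZ\cong\g_2$ and weight $1$ on $\bU/\bZ\cong\g_1$.

\smallskip
{\em Step 3: the field.} Let $E\subset\End(\bZ)$ be the ring generated by $H$, and $k\subset\Omega$ its center. The group $Z$ is an $E$-module. For $0\neq r\in k$ we have $rz\in Z$, so $\lambda(r)\in H$. The inverse of this element acts on $\bZ$ as $r^{-2}$, so $r\inv\in k$. Hence $k$ is a field, and $\lambda(k^\times)\subset H$.

By Lemma \ref{la:posner}, $k$ contains the traces of $H$ on $W^\bU$. The long roots are weights of $W$. As $\bG$ is ordinary, each coroot pairs with some long root to an integer that is non-zero in $\Omega$. Lemma \ref{la:descent} gives a $k$-structure on $\bG$ with $G\subset\bG(k)$. The cocharacter $\lambda$ is defined over $k$, since $\lambda(k^\times)\subset G$.

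\smallskip
{\em Step 4: the root groups.} The group $\gr_2U=Z$ is a non-zero $E$-submodule, so it is a $k$-subspace spanning $\g_2$. The group $\gr_1U$ is dense in $\g_1$ and stable under $\lambda(k^\times)$, so it is a $k$-subspace spanning $\g_1$. By \ref{ssec:lead}, $U=\bU(k)$. By \ref{ssec:points}, $\cX$ is the $\bG(k)$-orbit of $\bP$.

Take a maximal $k$-split torus in $\bL$, and let $v\neq0$ be the sum of its weights on the Lie algebra of $\bU$. Each element of the relative Weyl group sends $\bP$ to itself or to an opposite, hence sends $v$ to $\pm v$. The relative root system is irreducible, so it has rank one.
\end{proof}

\section*{SECOND PART: SMALL CHARACTERISTIC}

\section{The possible parabolic subgroups}

Now let $\bG$ be singular. Using a bijective isogeny in the types $A_1$, $B_n$, $C_n$, we may assume that $\bG$ is $\Sp_{2n}$ ($n\geq1$), $F_4$ or $G_2$. The Weyl group contains $-1$, so $t^\natural=t^2$. The commutator formulae reduce to the following rule, for $\alpha\neq-\beta$:
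\begin{equation}\label{eq:comm}
[\bU_\alpha,\bU_\beta]=1\iff(\alpha,\beta)\geq0 .
\end{equation}
The groups $\Sp_4$, $F_4$ and $G_2$ have a very special isogeny $\pi:\bG\to\bG$, which is bijective. In suitable coordinates it sends $x_\alpha(r)$ to $x_{\bar\alpha}(r)$ for long $\alpha$ and to $x_{\bar\alpha}(r^p)$ for short $\alpha$. Here $\alpha\mapsto\bar\alpha$ preserves positivity and exchanges the two lengths. On characters,
\[
\pi^*\tb=\ta,\qquad \pi^*\ta=p\tb .
\]

\begin{lemma}\label{la:center}
The roots of $\bZ$ are the conjugates of $\ta$ and $\tb$ under the Weyl group of $\bL$.
\end{lemma}

\begin{proof}
By (\ref{eq:comm}), a root $\beta$ of $\bU$ belongs to $\bZ$ if and only if $(\alpha,\beta)\geq0$ for all roots $\alpha$ of $\bU$. This condition is invariant under the Weyl group of $\bL$. If $\beta$ is dominant for $\bL$, it says that $\beta$ is dominant for $\bG$.
\end{proof}

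\begin{lemma}\label{la:noninv}
Let $\bP'\supset\bP$ be a maximal parabolic subgroup, with Levi factor $\bL'\supset\bL$. If $1$ lies in the closure of the $[\bL',\bL']$-conjugacy class of $u\in\bU$, then $u$ is not invertible.
\end{lemma}

\begin{proof}
Take the irreducible module whose highest weight is the fundamental weight belonging to $\bP'$, with highest and lowest weight vectors $w^\pm$. Let $c(g)$ be the coefficient of $w^+$ in $gw^-$. The function $c$ is invariant under conjugation by $[\bL',\bL']$ and vanishes at $1$. It does not vanish on $\bU^-\mu\bL\bU^-$.
\end{proof}

\begin{theorem}\label{th:cases}
After replacing $G$ by $\pi(G)$ if necessary, one of the following holds:
\begin{enumerate}
\item[(i)] $\bG=\Sp_{2n}$ and $\bP$ is maximal,
\item[(ii)] $\bG=F_4$ and $\bP$ is the normalizer of $\bU_\tb$,
\item[(iii)] $\bG$ has rank at least two, and $\bP$ is the common normalizer of $\bU_\ta$ and $\bU_\tb$.
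\end{enumerate}
\end{theorem}

\begin{proof}
Let $z\in Z^\#$.

{\em Type $C_n$.} Suppose that $\bP$ stabilizes an isotropic flag of dimensions $d_1<\dots<d_r$ with $r\geq2$. Since $z$ is invertible, it moves the largest member of the opposite flag to a subspace meeting it in $0$. So $z-1$ has rank at least $d_r$. If $d_1\geq2$, the roots of $\bZ$ are the $e_i+e_j$ with $i,j\leq d_1$, and this rank is at most $d_1$, a contradiction. If $d_1=1$, they are the $e_1+e_j$ with $j\leq d_2$, and the rank is at most $2$. So the dimensions are $1,2$, which is case (iii).

{\em Type $F_4$.} Here $\ta$ and $\tb$ are the first and the fourth fundamental weight. Let $\bP_i$ denote the maximal parabolic subgroups, and suppose that $\bP\subset\bP_2$. By Lemma \ref{la:center}, $z$ lies in the center of $R_u(\bP_2)$, which is a product of two long and three short root groups. By (\ref{eq:comm}), the derived Levi group $\SL_2\times\SL_3$ acts on this center as on $\Omega^2\oplus\Omega^3$. Every orbit has $0$ in its closure, which contradicts Lemma \ref{la:noninv}. Since $\pi$ exchanges $\bP_2$ with $\bP_3$ and $\bP_1$ with $\bP_4$, only (ii) and (iii) remain.

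{\em Type $G_2$.} We have to show that $\bP$ is not maximal. Otherwise, using $\pi$, we may assume that it normalizes $\bU_\ta$. Then $\lambda=\ta^\vee$ has weight $2$ on $\bU_\ta=[\bU,\bU]$ and weight $1$ on the four-dimensional quotient $\g_1$. By (\ref{eq:comm}), the radical $Y$ of the commutator form on $\g_1$ is the sum of the two short root spaces.

As $U$ is not abelian, $Z_0:=U\cap\bU_\ta$ contains some $z_0\neq1$. Let $k$ be the ring of all $r\in\Omega$ with $rZ_0\subset Z_0$. If $r\neq0$ and $rz_0\in Z_0$, then $\lambda(r)\in H$ by Lemma \ref{la:inv}, so $r^{\pm2}\in k$. Likewise $(r+1)^2\in k$, and hence $r\in k$. Thus $k$ is a field, $Z_0=kz_0$, and $\lambda(k^\times)\subset H$.

The $k$-space $\gr_1U$ spans $\g_1$. Its image in $\g_1/Y$ has $k$-dimension $2$, because the commutator form takes values in $kz_0$ on it. Hence $U$ contains an element $yz'$, where $z'\in\bU_\ta$ and $y\neq1$ lies in the product of the two short root groups. Conjugation by $\lambda(-1)$ gives $y\inv z'\in U$, so $y^2\in U^\#$. But this product of root groups is the natural module of $[\bL,\bL]=\SL_2$, which contradicts Lemma \ref{la:noninv}.
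\end{proof}

\section{Jordan algebras and pseudo-quadratic forms}

\begin{theorem}\label{th:sp}
In case {\rm(i)}, $\cX$ is of type {\rm(J)} if $U$ is abelian, and of type {\rm(Q)} otherwise.
\end{theorem}

\begin{proof}
Write the natural module as $V_+\oplus V_0\oplus V_-$, where $\bP$ and $\bP^-$ stabilize $V_+$ and $V_-$. These two subspaces are dual to each other, of dimension $d$, say. An element of $\bU$ sends $x\in V_-$ to $x+vx+tx$. Denoting adjoints by a star, we identify it with the pair
\[
(v,t)\in\Hom(V_-,V_0)\times\Hom(V_-,V_+),\qquad t+t^*=v^*v .
\]
The group law is $(v,t)(w,s)=(v+w,t+s+v^*w)$. The pair $(v,t)$ is invertible if and only if $t$ is bijective. In that case $\mu(v,t)$ acts on $V_-$ by $t$ and on $V_0$ by $1+vt\inv v^*$.

Given $(0,t_0)\in U^\#$, we may identify $V_-$ with $V_+$ by $t_0$. Then $t_0=1$, and the star becomes an involution $\sigma$ of $\End(V_+)$. The inversion $\tau=\mu(0,1)$ acts on points by $(v,t)\mapsto(vt\inv,t\inv)$. For $(v,t)\in U^\#$, the element $\mu(v,t)\tau\inv$ of $H$ acts on $V_+$ by $t$. For $(0,s)\in U^\#$, the element $\mu(0,s)\tau\inv$ acts on $\bU$ by
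\begin{equation}\label{eq:hua}
(v,t)\mapsto(vs,sts).
\end{equation}

\smallskip
{\em The abelian cases.} If $V_0=0$, these formulae show that $U$ is a Jordan division subring of the algebra of $\sigma$-symmetric elements, with $\tau(t)=t\inv$.

If $d=1$, then $\bU$ is a vector space under $r(v,t)=(rv,r^2t)$, and $q(v,t)=t$ is a quadratic form on it. Choose $\epsilon\in U^\#$, and scale $q$ so that $q(\epsilon)=1$. Then $\mu(\epsilon)$ acts on points by $u\mapsto q(u)\inv(u+q(u,\epsilon)\epsilon)$, where $q(\cdot,\cdot)$ is the polar form. This is the inversion of the Jordan algebra of $(q,\epsilon)$. By Hua's identity, $U$ is a Jordan division subring. In both cases $\cX$ is of type (J).

\smallskip
{\em The non-abelian case.} Now let $d\geq2$ and $V_0\neq0$. The commutator map $[v,w]=v^*w+w^*v$ on $\Hom(V_-,V_0)$ is then non-degenerate. Put
\[
\Lambda=\{v\mid(v,t)\in U\text{ for some }t\},\qquad D_0=\{s\mid(0,s)\in U\},
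\]
and let $D_1\subset D_0$ be the additive group generated by $[\Lambda,\Lambda]$. By density, $\Lambda$ spans $\Hom(V_-,V_0)$, so $D_1\neq0$. Choose $t_0\in D_1$, so that $1\in D_1$. Let $D$ be the subring of $\End(V_+)$ generated by $D_0$, and $k=D\cap\Omega$.

By (\ref{eq:hua}) and its inverse, $\Lambda D\subset\Lambda$, and $D_0$ contains the inverses of its non-zero elements. For $r\in k$ we get $rD_1\subset D_1$, hence $r\in D_0$. So $k$ is a field.

Suppose that $D=k$. Then $[\cdot,\cdot]$ is $k$-valued on $\Lambda$, and by non-degeneracy $\Lambda$ is a $k$-form of $\Hom(V_-,V_0)$. For $(v,t)\in U$, the class $Q(v)$ of $t$ modulo scalars depends only on $v$. It satisfies $Q(vr)=r^2Q(v)$ for $r\in k$, and $Q(v+w)=Q(v)+Q(w)+v^*w$. So $Q$ extends to a quadratic map on $\Hom(V_-,V_0)$. Hence $U$ lies in a closed set of dimension at most $\dim\Hom(V_-,V_0)+1<\dim\bU$, a contradiction.

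Thus $D$ does not consist of scalars. It is the ring generated by the action on $V_+$ of the elements $\mu(0,s)\mu(0,s')\inv$, with $s,s'\in D_0\setminus\{0\}$. These elements are permuted by $H$. So $H$ normalizes $D$, and by density $\GL(V_+)$ normalizes the algebra $\Omega D$. Therefore $\Omega D=\End(V_+)$. By Lemma \ref{la:posner}, $D$ is a central simple $k$-algebra and a $k$-form of $\End(V_+)$.

We claim that $t\in D$ for all $(v,t)\in U$. We may assume $v\neq0$. For each $s\in D_0$, the map $t+s$ is induced by an element of $H$, so it normalizes $D$. By the Skolem--Noether theorem it is a scalar multiple of an element of $D$. Write $t=\alpha c$ with $\alpha\in\Omega$, $c\in D$, and choose $s\in D_0\setminus\Omega c$. Since a non-zero multiple of $\alpha c+s$ lies in the $k$-form $D$, we get $\alpha\in k$, as claimed.

By the group law, $f(v,w):=v^*w$ lies in $D$ for $v,w\in\Lambda$. These values generate additively a non-zero two-sided ideal, hence all of $D$. So $D_1=\{c+c^\sigma\mid c\in D\}$. Now consider the set of $a\in D$ such that
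\begin{equation}\label{eq:module}
(va,a^\sigma ta)\in U\qquad\text{for all }(v,t)\in U.
\end{equation}
It contains $D_0$ and is closed under products. It is also closed under sums: the product of the pairs for $a$ and $b$ differs from the pair for $a+b$ by $(0,c+c^\sigma)$, where $c=b^\sigma ta$. So (\ref{eq:module}) holds for all $a\in D$.

If $a\neq0$, choose $v\in\Lambda$ with $va\neq0$. Then $a^\sigma ta$ is bijective, and so is $a$. Thus $D$ is a division algebra. The map $q(v)=t+D_0$ satisfies the two identities of (Q). It vanishes only at $0$, since $(v,0)$ is not invertible. Finally, pairing with finitely many elements of $\Lambda$ that span $\Hom(V_-,V_0)$ shows that $f$ is non-degenerate and that $\Lambda$ has finite dimension over $D$.
\end{proof}

\section{The mixed case}

We write the roots of $F_4$ as $\pm e_i\pm e_j$, $\pm e_i$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$, so that $\ta=e_1+e_2$ and $\tb=e_1$. Let $\rho_s$ and $\rho_l$ be the irreducible representations of highest weight $\tb$ and $\ta$. For $F_4$ and $G_2$, each coroot pairs to $1$ with some short root, so Lemma \ref{la:descent}(2) applies to $\rho_s$. Whenever $\pi$ is defined, $\rho_l$ is equivalent to $\rho_s\circ\pi$.

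\begin{theorem}\label{th:mixed}
In case {\rm(ii)}, $\cX$ is of type {\rm(M)}.
\end{theorem}

\begin{proof}
The cocharacter $\lambda=\tb^\vee$ has weight $1$ on eight short roots, and weight $2$ on the roots $e_1$, $e_1\pm e_j$ of $\bZ$. By (\ref{eq:comm}), $[\bU,\bU]=\bU_\tb$. The quotient $Y=\bZ/\bU_\tb$ is the six-dimensional irreducible $\bL$-module of highest weight $\ta$. As a group with an action of $\lambda$, we have $\bU/\bU_\tb=\g_1\times Y$.

Let $k$ be the ring generated by $\tb(H)$. The group $U\cap\bU_\tb$ is a non-zero $k$-module. By Lemma \ref{la:inv}, $\lambda(r)\in H$ for $0\neq r\in k$, so $k$ is a field. Lemma \ref{la:descent}, applied to $\rho_s$, gives a $k$-structure on $\bG$ with $G\subset\bG(k)$.

Let $\ell$ be the center of the ring $E$ generated by $H$ in $\End(Y)$. Since $H$ preserves the $k$-form $Y(k)$ and contains $\lambda(k^\times)$, we have $k^2\subset\ell\subset k$. So $\ell$ is a field, and it contains the traces of $H$ on $Y$. Apply Lemma \ref{la:descent}(1) to $\rho_s\circ\pi$. This gives an $\ell$-structure on the target $\bar\bG$ of $\pi$ such that $\pi(G)\subset\bar\bG(\ell)$. By density, $\pi$ is defined over $k$, and $\pi(\bP)$ over $\ell$. Thus $G\subset\Gamma$, with $\Gamma$ as in (M).

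We compare $U$ and $\Gamma\cap\bU$ in the three layers $\bU_\tb$, $Y$ and $\g_1$. In the first and the last, $U$ gives a spanning $k$-subspace, hence all $k$-points.

Let $M$ be the image of $Z$ in $Y$. Suppose that $M=0$. Then the image of $U$ in $\g_1\times Y$ is the graph of an additive map $s:\g_1(k)\to Y$ with $s(rv)=r^2s(v)$. The closure of this graph has dimension $8$, contrary to density. So $M$ is a non-zero $E$-module, hence an $\ell$-subspace spanning $Y$. On the other hand, $\pi$ embeds $Y$ linearly into the first layer of $\pi(\bU)$, and it sends the image of $\Gamma\cap\bZ$ to $\ell$-points. This image therefore equals $M$. Hence $U=\Gamma\cap\bU$, and \ref{ssec:points} applies.
\end{proof}

\section{The twisted cases}\label{sec:twisted}

In case (iii) we have $\bZ=\bU_\tb\times\bU_\ta$, and $\bL$ acts on the two factors by the characters $\tb$ and $\ta$. These characters map the two-dimensional torus $\bS$ onto $\Omega^\times\times\Omega^\times$.

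\subsection{The Tits endomorphism}

\begin{lemma}\label{la:theta}
The subring $R$ of $\Omega\times\Omega$ generated by the pairs $(\tb(h),\ta(h))$, $h\in H$, is the graph of an embedding $\theta:k\to\Omega$ of a subfield $k$. If $t\in\bS$ and $(\tb(t),\ta(t))\in R$, then $t^2\in H$.
\end{lemma}

\begin{proof}
An element of $\bU_\tb$ or of $\bU_\ta$ is centralized by a one-dimensional subtorus of $\bS$. By Lemma \ref{la:inv}, both coordinates of each element of $Z^\#$ are therefore non-zero. As $Z$ is a non-zero $R$-module, both projections of $R$ are injective. So $R$ is the graph of an embedding of a ring $k$. The last assertion follows from Lemma \ref{la:inv}. It shows that $r^{-2}\in k$ for $0\neq r\in k$, so $k$ is a field.
\end{proof}

\begin{lemma}\label{la:twist}
The group $\bG$ is $\Sp_4$, $G_2$ or $F_4$, and $\theta$ is a Tits endomorphism of $k$. For $\Sp_4$, replace $G$ by $\pi(G)$. Then $\bG$ has a $k$-structure for which $\bS$ is split, and there is a very special $k$-isogeny $\varphi:\bG\to\bG^\theta$ such that $\varphi^\theta\circ\varphi$ is the Frobenius morphism and
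\[
G\subset\Gamma:=\{g\in\bG(k)\mid\varphi(g)=\theta(g)\}.
\]
\end{lemma}

\begin{proof}
For $\rho=\rho_s$ or $\rho_l$, the space $W^\bU$ is a line $\Omega w$. Define $c=c_s$, resp.\ $c_l$, by $e\rho(g)w=c(g)w$. By irreducibility, $\dim W$ is the rank of the matrix $(c(ab))_{a,b\in G}$. If $M=(c(a_ib_j))$ is an invertible submatrix of this size, then the matrix of $\rho(g)$ in the basis $\rho(b_j)w$ is $M\inv(c(a_igb_j))$.

By (\ref{eq:corner}), $c_s$ takes values in $k$ on $G$, and $c_l=\theta\circ c_s$. So both representations have the same dimension, and in suitable bases
\[
\rho_l(g)=\theta(\rho_s(g))\qquad\text{for all }g\in G .
\]
For $\Sp_{2n}$, the representation $\rho_l$ is the Frobenius twist of the natural one, whereas $\rho_s$ has at least $2n(n-1)$ weights. Thus $n=2$. In this case $\rho_s$ is the natural representation composed with $\pi$.

After the indicated replacement, we thus have the following in all three cases. The group $\bG$ is a closed irreducible subgroup of some $\GL_m$, with $G\subset\GL_m(k)$. There is a conjugation $\iota$ in $\GL_m$ such that $\varphi:=\iota\circ\pi$ agrees with $\theta$ on $G$. If $\chi$ is the highest weight of the inclusion, then $\chi(H)$ generates $k$, and $\theta(\chi(h))=(\pi^*\chi)(h)$ for $h\in H$.

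The groups $\bG$, $\bP$, $\bL$ are defined over $k$. Since the Dynkin diagram has no automorphisms, all characters of $\bL$ are defined over $k$, and $\bS$ is split. In particular $(\pi^*\chi)(H)\subset k$, so $\theta(k)\subset k$.

Taking closures, we see that $\varphi$, and hence $\iota$, maps $\bG,\bP,\bL$ onto $\bG^\theta,\bP^\theta,\bL^\theta$. By density, $\varphi$ is defined over $k$. Again because there are no diagram automorphisms, $\psi^\theta\circ\iota=\psi$ for every character $\psi$ of $\bL$. Therefore
\[
\theta(\psi(h))=\psi^\theta(\varphi(h))=(\pi^*\psi)(h)\qquad(h\in H).
\]
For $\psi=\pi^*\chi$ this reads $\theta^2(\chi(h))=\chi(h)^p$, so $\theta$ is a Tits endomorphism. Finally, $\varphi^\theta\circ\varphi$ agrees with the Frobenius morphism on the dense set $G$.
\end{proof}

In the types $C_2$ and $G_2$, the group $\bG$ is split. Let $\alpha$ be the short and $\beta$ the long simple root. Rescaling $x_\beta$, we get $\varphi(x_\beta(r))=x^\theta_\alpha(r)$. The condition on $\varphi^\theta\circ\varphi$ then forces $\varphi(x_\alpha(r))=x_\beta^\theta(r^p)$. So $\Gamma$ is the usual Suzuki or Ree group of $(k,\theta)$.

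\subsection{Suzuki groups}
The Moufang set of the Suzuki group is given by the formulae (S) with $\Lambda=k$; see \cite{Ti62}. The point $(x,y)$ has homogeneous coordinates $(1,x,y,N(x,y))$ in the natural module. The maps $(x,y)\mapsto(rx,r^{1+\theta}y)$, $r\in k^\times$, are automorphisms, and $\mu(0,1)=\tau$. The {\em Hua map} $\mu(a,b)\tau\inv$ multiplies the highest weight vector by $N=N(a,b)$. Hence it acts on points by
\begin{equation}\label{eq:szhua}
(x,y)\mapsto(N^{2-\theta}x,N^\theta y).
\end{equation}

\begin{lemma}\label{la:suzuki}
Let $\cY$ be a Moufang subset of this Moufang set, containing $0$ and $\infty$. After applying an automorphism, we may assume that $(0,1)\in\cY$. Then $\cY=(\Lambda\times\Lambda)\cup\{\infty\}$, where $\Lambda=\{b\mid(0,b)\in\cY\}$, and $\cY$ is of type {\rm(S)} over the field generated by $\Lambda$.
\end{lemma}

\begin{proof}
The square of $(a,b)$ is $(0,a^{1+\theta})$. The map $r\mapsto r^{1+\theta}$ of $k^\times$ is bijective, with inverse $r\mapsto r^{\theta-1}$. This gives the normalization. Now $\tau$ and the Hua maps of the points of $\cY$ preserve $\cY$.

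For $0\neq b\in\Lambda$, (\ref{eq:szhua}) gives $b^{\pm2}\Lambda\subset\Lambda$. So $b\inv\in\Lambda$, and $\tau(0,b\inv)=(b^{\theta-1},0)\in\cY$. Together with the formula for squares, this shows that
\[
\cY\setminus\{\infty\}=A\times\Lambda,\qquad\text{where }A=\{a\mid a^{1+\theta}\in\Lambda\}.
\]
For $b\in\Lambda$, the Hua map of $(1,b)$ multiplies $\Lambda$ by $1+b^\theta+b^2$. Hence $b^\theta\Lambda\subset\Lambda$. The ring $k_0$ generated by $\Lambda$ is a field, since its squares lie in $\Lambda$. We have shown that $k_0^\theta\Lambda\subset\Lambda$, and in particular $k_0^\theta\subset\Lambda\subset k_0$.

If $a\in\Lambda$, then $a^\theta a\in\Lambda$. Conversely, if $0\neq b=a^{1+\theta}\in\Lambda$, then $a=b^\theta b\inv\in\Lambda$. So $A=\Lambda$.
\end{proof}

\subsection{Ree groups and groups of outer type $F_4$}

\begin{theorem}\label{th:twisted}
In case {\rm(iii)}, $\cX$ is of type {\rm(S)} or {\rm(R)}.
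\end{theorem}

\begin{proof}
For $\Sp_4$, apply Lemmas \ref{la:twist} and \ref{la:suzuki}. For $G_2$ and $F_4$, it suffices by \ref{ssec:points} to show that $U=\Gamma\cap\bU$.

We use leading terms for $\bS$, with a height such that $\hgt(\ta)=\sqrt p\,\hgt(\tb)>0$. Then $\hgt(\bar\alpha)=\hgt(\alpha)/\sqrt p$ for every long root $\alpha$. Let $u\in\Gamma\cap\bU_{\geq\gamma}$. Since $\varphi(u)=\theta(u)$, we have $\pi(u)\in\bU_{\geq\gamma}$. So $u$ has no long root coordinate of weight $\gamma$. Thus $\gr_\gamma(\Gamma\cap\bU)$ consists of $k$-points of the sum $\g^s_\gamma$ of the short root spaces of weight $\gamma$.

Each non-zero $\g_\gamma^s$ is an $\bL$-module, and it is irreducible since its weights form one orbit of the Weyl group of $\bL$. As $\gr_\gamma U$ is stable under $H$, it is enough to prove that {\em $\gr_\gamma U$ is a non-zero $k$-subspace whenever $\g_\gamma^s\neq0$.}

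\smallskip
{\em Type $G_2$.} Let $\alpha$, $\beta$ be the short and the long simple root, of heights $1$ and $\sqrt3$. The weights to consider are $\alpha$, $\alpha+\beta$ and $2\alpha+\beta$. We get non-zero leading terms from a general element of $U$, a general commutator, and an element of $Z^\#$, respectively.

For $r\in k^\times$, take $t\in\bS$ with $\tb(t)=r$ and $\ta(t)=r^\theta$. The three weights take the values $r^{2-\theta}$, $r^{\theta-1}$ and $r$ at $t$, and $t^2\in H$ by Lemma \ref{la:theta}. Since $(2-\theta)(2+\theta)=1$ and $(\theta-1)(\theta+1)=2$, each $\gr_\gamma U$ is stable under all fourth powers of $k$. The sums of fourth powers form an infinite subfield $k_0$. Interpolating $(r+c)^4$ in $c\in k_0$ gives $4r\in k_0$ for all $r\in k$. So $k_0=k$, as required.

\smallskip
{\em Type $F_4$.} The roots of $\bL$ lie in the plane of $e_3,e_4$, and we may take $\hgt(e_2)=1$, $\hgt(e_1)=1+\sqrt2$. The weights to consider are, in increasing order,
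\[
\gamma_-=\tfrac12(e_1-e_2),\qquad e_2,\qquad\gamma_+=\tfrac12(e_1+e_2),\qquad e_1 .
\]
Let $\bK\cong\Sp_4$ be generated by the root groups in the plane of $e_1,e_2$. It commutes with $[\bL,\bL]$ by (\ref{eq:comm}). So it is the derived group of the centralizer of any maximal torus $\bT'$ of $[\bL,\bL]$. Choosing $\bT'$ over $k$, we see that $\bK$ is defined over $k$. Its maximal torus $\bS$ is split, and $\varphi(\bK)=\bK^\theta$. Thus $\Gamma\cap\bK$ is the Suzuki group of $(k,\theta)$.

Let $\cY=\cX\cap(\bK\cdot\infty)$. A point $u\cdot0$ of $\cY$, with $u\in U$, is fixed by $\bT'$. So $u$ centralizes $\bT'$ and lies in $\bK$. Hence $U\cap\bK$ is transitive on $\cY\setminus\{\infty\}$, and likewise $U^-\cap\bK$ on $\cY\setminus\{0\}$. So $\cY$ is a Moufang subset of the Suzuki Moufang set.

As $Z$ is a non-zero $R$-module, it equals $\Gamma\cap\bZ$. In Lemma \ref{la:suzuki} we therefore have $\Lambda=k$, and $\cY$ is the whole Suzuki Moufang set. This settles the weights $e_2$ and $e_1$.

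It also shows that all Hua maps (\ref{eq:szhua}) belong to $H\cap\bS$. On them, $\gamma_+$ takes the value $N$, being the highest weight of the natural module of $\bK$. The weight $e_1=\pi^*\gamma_+$ takes the value $N^\theta$, so $\gamma_-$ takes the value $N^{\theta-1}$. The ring generated by the values $N$ contains $N(1,b)+N(0,b)+1=b$, so it is $k$. The ring generated by the values $N^{\pm(\theta-1)}$ contains $N(a,0)^{\theta-1}=a^\theta$ for all $a\in k^\times$. Hence it contains every $N=N^\theta N^{1-\theta}$, and it is $k$ as well. So $\gr_{\gamma_\pm}U$ are $k$-subspaces.

Finally, $\gr_{\gamma_-}U\neq0$ by density, since $\gamma_-$ is the lowest weight of $\bU$. The bracket with a non-zero element of $\g^s_{e_2}$ maps $\g_{\gamma_-}$ bijectively onto $\g_{\gamma_+}$. Taking commutators in $U$, we get $\gr_{\gamma_+}U\neq0$.
\end{proof}

\noindent
Theorem \ref{th:main} now follows from Lemma \ref{la:quot} and Theorems \ref{th:closure}, \ref{th:ordinary}, \ref{th:cases}, \ref{th:sp}, \ref{th:mixed} and \ref{th:twisted}.

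\section{Back to Jordan geometries}

We use two known facts on a special Moufang set. First, each $u\in U$ with $u^2\neq1$ is conjugate to $u^4$ under $H$ (\cite[\S4]{DS08}). Second, $U$ has no non-trivial proper $H$-invariant subgroup, unless it is an elementary abelian $2$-group (\cite{SW08}).

\begin{proof}[Proof of Theorem \ref{th:jordan}]
(1)$\Rightarrow$(2). Let $G\subset\GL_n(\Omega)$. For $u\in U$, either $u^2=1$, or the eigenvalues of $u$ are permuted by $\zeta\mapsto\zeta^4$. So all eigenvalues are roots of unity of bounded order. The characteristic polynomial is then constant on the identity component $\bU^\circ$ of the closure of $U$, and $\bU^\circ$ is unipotent. The group $U\cap\bU^\circ$ is infinite and nilpotent, so its center is a non-trivial abelian $H$-invariant subgroup of $U$. By the second fact, $U$ is abelian.

(2)$\Rightarrow$(3). Here the proof of Theorem \ref{th:main} applies, with $\bU$ abelian. This excludes cases (ii) and (iii), and case (i) gives type (J). There remains the ordinary case with $\bU=\bZ$. As $\bG$ is adjoint, $\lambda/2$ is then a cocharacter over $k$ with weights $-1,0,1$ on $\g$. By Loos \cite[\S4]{Lo79}, $(\bU(k),\bU^-(k))$ is a quadratic Jordan pair, and $\bU^-$ acts on the open cell $\bU$ by quasi-inverses. For $x\neq0$, the operator $Q(x)$ is, up to sign, the map $\mathrm{Lie}\,\bU^-\to\mathrm{Lie}\,\bU$ induced by $\mu(x)$. So every non-zero element is invertible. The pair is thus that of a quadratic Jordan division algebra, and $\cX$ is its Moufang set.

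(3)$\Rightarrow$(1). Here $\tau(x)=-x\inv$ (\cite{DW06}), which commutes with $x\mapsto-x$.

Finally, consider a Jordan geometry as in the theorem. By the symmetry axiom $J^{00}_\infty=J^{\infty\infty}_0$ of \cite{Be13}, one and the same permutation is the group inverse in both charts $\cX\setminus\{\infty\}$ and $\cX\setminus\{0\}$. So the Moufang set of translation groups is special. An infinite special Moufang set is proper (see \cite[\S1]{Gr24}), and hence (3) holds. The inversion $J^{xz}_a$ fixes $a$ and acts on $\cX\setminus\{a\}$ by $y\mapsto x-y+z$, so it is determined by the root groups. The geometry is therefore the projective line of the Jordan algebra.
\end{proof}

\end{document}
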